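\documentclass[envcountsame,envcountsect]{llncs}
\usepackage{amsmath,amssymb,enumerate,times}

\newcommand{\NC}{\mathsf{NC}}
\newcommand{\Ptime}{\mathsf{P}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\dom}{\mathsf{dom}}
\newcommand{\per}{\mathsf{per}}
\newcommand{\off}{\mathsf{off}}
\newcommand{\spl}{\mathsf{split}}
\newcommand{\cmp}{\mathsf{compact}}
\newcommand{\rest}{\mathord\restriction}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\epsilon}{\varepsilon}

\begin{document}

\title{Equivalence of straight-line programs is in NC}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
The parallel complexity of equality testing for compressed words is studied.
A straight-line program (SLP) is a context-free grammar that generates exactly
one word, which can be exponentially longer than the grammar. Whether two SLPs
generate the same word was known to be decidable in $\Ptime$ and in
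$\mathsf{coRNC}^2$. A deterministic $\NC^3$-algorithm is presented; in
particular, polylogarithmic space suffices. This answers a question of K\"onig
and Lohrey. Unless $\Ptime=\NC$, it refutes the conjecture of G\k{a}sieniec,
Gibbons, and Rytter that the problem is $\Ptime$-complete. The same upper bound
is obtained for the isomorphism problem for regular words given by acyclic
DFAs, and for equality of SLP-compressed ultimately periodic $\omega$-words.
\end{abstract}

\section{Introduction}

Straight-line programs (SLPs) are the standard model for algorithms that work
on compressed words without decompressing them, see \cite{Loh12} for a survey.
An SLP with $n$ variables can generate a word of length $2^{n-1}$. The most
basic problem in this area is the {\em equivalence problem}: do two given SLPs
generate the same word? Polynomial time algorithms were found independently by
Plandowski \cite{Pla94}, by Hirshfeld, Jerrum, and Moller \cite{HJM96}, and by
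Mehlhorn, Sundar, and Uhrig \cite{MSU97}; for faster ones see
\cite{Lif07,Jez15}. These algorithms are subroutines in verification,
combinatorial group theory, and algorithmic model theory. For instance, Lohrey
and Mathissen \cite{LM11} build on Plandowski's result in order to show that
isomorphism of regular words given by DFAs is $\Ptime$-complete. The special
case of acyclic DFAs is the equivalence problem for SLPs, and they close their
paper by asking for its complexity.

All the algorithms above work through the grammar, or through the length
scales of the generated word, one step after the other. G\k{a}sieniec,
Gibbons, and Rytter \cite{GGR99} conjectured that the equivalence problem is
$\Ptime$-complete. Indeed, Lifshits and Lohrey \cite{LL06} proved that even
computing the letter at a given position of an SLP-compressed word is
$\Ptime$-complete. Evidence against the conjecture came from K\"onig and Lohrey
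\cite{KL18}, who placed the equivalence problem in $\mathsf{coRNC}^2$ by
a reduction to polynomial identity testing for skew circuits with big powers.
Another randomized parallel algorithm is due to Balaji, Perifel,
Shirmohammadi, and Worrell \cite{BPSW21}. Membership in $\NC$ is stated as an
open problem in \cite{KL18}, and we are not aware of any earlier
polylogarithmic space bound.

Our main result states that the equivalence problem for SLPs belongs to
$\NC^3$ (Theorem~\ref{thm:main}). Hence it can be solved in deterministic
space $O(\log^3 n)$, and the conjecture from \cite{GGR99} holds only if
$\Ptime=\NC$. The algorithm does not use fingerprints. Like Plandowski's
algorithm, it replaces assertions of the form ``these two factors are equal''
by assertions about shorter factors, and it uses periodicity to keep their
number small. The difference is that we precompute {\em tables} that carry an
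assertion across many length scales at once, and that we double the number of
these scales in each parallel round. A table for the large scales has to be
built before anything is known about the small scales. We therefore require it
to be correct for every way of filling in the small scales; we call these
{\em labelings}.

A table has to serve exponentially many relative positions (offsets) of two
factors. The proof that it nevertheless has polynomial size rests on three
ingredients: (i) at the resolution of the table, only polynomially many
offsets admit a non-periodic match, even if the labeling may depend on the
offset; (ii) the remaining offsets can be sorted out in parallel; and (iii) for
these remaining offsets, an assertion can be replaced by two periodicity
conditions that do not mention the exact offset. Because of (iii), the
algorithm never has to locate an arbitrary position in a derivation tree.

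Let us mention the ideas that we borrow. Splitting and compacting assertions
comes from \cite{Pla94}. Identifying a factor by the lowest node above it is
standard in compressed pattern matching, see e.g.~\cite{Lif07}. The proof of
(i) encodes words by polynomials, as in \cite{BKLPR02,KL18}, and it derives
periodicity from an annihilating polynomial together with a bound on the
number of factors, a principle familiar from \cite{KS20}. Merging layers while
keeping a summary of polynomial size is reminiscent of identity tests for
algebraic branching programs \cite{RS05,FS13}. Apart from the theorem of Fine
and Wilf and basic facts about $\NC$, the proof is self-contained.

\section{Preliminaries}

\subsection{Complexity theory}

By $\NC^k$ we denote the problems and functions that are computed by
logspace-uniform Boolean circuits of polynomial size, fan-in two, and depth
$O(\log^k n)$. We use the following standard facts, see \cite{Cook85}.
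Iterated addition, comparison, and sorting of binary numbers are in $\NC^1$.
Logspace computable functions are in $\NC^2$, and so is counting the paths
between two nodes of a directed acyclic graph. Every problem in $\NC^k$ can be
solved in deterministic space $O(\log^k n)$ \cite{Bor77}.

\subsection{Intervals and periods}

An {\em interval} is a finite interval of $\Z$; its length is its cardinality.
For $I=[s,t]$, $a\geq 0$, and $d\in\Z$ let
$$
I^{+a}=[s-a,t+a],\qquad I^{-a}=[s+a,t-a],\qquad I+d=[s+d,t+d].
$$
If $w$ is a mapping that is defined on $I$, then we regard the restriction
$w\rest I$ as a word of length $|I|$. It has {\em period} $p\geq 1$ if
$w(s)=w(s+p)$ whenever $s,s+p\in I$. It is {\em $\ell$-periodic} if it has some
period $p\leq\ell$. Both properties are inherited by subintervals. By the
theorem of Fine and Wilf \cite{FW65}, two mappings on $\Z$ with periods $p$ and
$q$ that agree on $p+q$ consecutive integers are equal.

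\begin{lemma}\label{lem:chain}
Let $C_1,\ldots,C_q$ be intervals such that any two consecutive ones share at
least $2\ell$ elements, and let $u,v$ be mappings on their union $C$. Assume
that for every $t$, the words $u\rest C_t$ and $v\rest C_t$ are equal or both
$\ell$-periodic. Then $u\rest C$ and $v\rest C$ are equal or both
$\ell$-periodic.
\end{lemma}

\begin{proof}
Assume that $u$ and $v$ agree on $C_t$ and are both $\ell$-periodic on a
neighbor $C_{t\pm1}$. Their periodic extensions from $C_{t\pm1}$ to $\Z$ agree
on $2\ell$ consecutive integers, so $u$ and $v$ agree on $C_{t\pm1}$ too.
Hence, equality on one $C_t$ implies equality on $C$. Otherwise, $u$ is
$\ell$-periodic on every $C_t$. The periodic extensions from consecutive
intervals coincide, so $u\rest C$ is $\ell$-periodic. The same holds for $v$.
\qed
\end{proof}

\subsection{Straight-line programs}

An {\em SLP} $\mathbb{A}$ is an acyclic context-free grammar with exactly one
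rule for each variable. We assume that all rules have the form $X\to YZ$ or
$X\to a$ for a letter $a$; for nonempty words this form can be established in
$\NC^2$. Let $\val(X)$ be the word derived from $X$, let $|X|$ be its length,
and let $\val(\mathbb{A})$ be the word derived from the start variable. The
numbers $|X|$ count paths, so they can be computed in $\NC^2$.

We number the positions of $\val(X)$ relative to the border between the two
children of $X$. That is, $\dom(X)=[-|Y|,|Z|-1]$ if $X\to YZ$, and
$\dom(X)=\{0\}$ if $X\to a$. A node $\nu$ with label $Z$ in the derivation tree
of $X$ occupies a subinterval $\dom(Z)+o(\nu)$ of $\dom(X)$. We call $o(\nu)$
the {\em origin} and $|Z|$ the length of $\nu$. Let $K\subseteq\dom(X)$ be an
interval with $|K|\geq2$, let $\nu$ be the lowest node that contains $K$, and
let $Z$ be its label. The pair $(Z,K-o(\nu))$ is the {\em hook} of $K$. Note
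that $\nu$ is the only node whose interval contains $K$ and for which
$K-o(\nu)$ contains $-1$ and $0$.

By \cite{LL06} we cannot expect to compute arbitrary hooks in $\NC$. The next
lemma allows us to compute the hook of $K$ if the distance of $K$ from $0$ is
polynomial in units of $|K|$.

\begin{lemma}\label{lem:nav}
Given an SLP, a variable $X$, a binary number $\ell\geq1$, and a unary number
$c$, we can list in $\NC^2$ the labels and origins of all nodes in the
derivation tree of $X$ that have length at least $\ell$ and meet
$[-c\ell,c\ell]$.
\end{lemma}

\begin{proof}
Call a node big if its length is at least $\ell$, and minimal if it is big and
has no big child. Minimal nodes are pairwise disjoint. Consider a big node
$\nu$ in the left subtree of the root that meets $[-c\ell,c\ell]$, and let
$\nu'$ be its rightmost minimal descendant (possibly $\nu$ itself). The minimal
nodes of the left subtree to the right of $\nu'$ lie to the right of $\nu$, so
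there are at most $c$ of them. Hence $\nu$ lies on the path to the $q$-th
minimal node from the right, for some $q\leq c+1$.

The number $\gamma(Y)$ of minimal nodes in the tree of $Y$ is a number of paths
and can be computed in $\NC^2$. Given these numbers, we can follow the path for
$q$ in logspace. At a rule $Y\to Y_1Y_2$ we move to $Y_2$ if
$q\leq\gamma(Y_2)$. Otherwise we move to $Y_1$ and subtract $\gamma(Y_2)$ from
$q$. The origins along the path are obtained by iterated addition. We treat the
right subtree symmetrically, and finally remove duplicates and all nodes that
are not asked for.
\qed
\end{proof}

\begin{lemma}\label{lem:rep}
Consider an SLP with $n$ variables, a number $a\geq2$, and an interval
$K\subseteq\dom(X)$ with $|K|\geq(n+1)a$. Then $K$ contains two intervals $A$
and $A+g$ of length $a$ with the same hook, where $1\leq g\leq na$. If
$K\subseteq[-ca,ca]$ for a unary number $c$, then such a number $g$ can be
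computed in $\NC^2$.
\end{lemma}

\begin{proof}
There are at most $n(a-1)$ hooks of length $a$. So two of the first $n(a-1)+1$
subintervals of $K$ of length $a$ have the same hook. To find them, list the
nodes with Lemma~\ref{lem:nav}. For each node $\nu$, consider those of our
subintervals for which $\nu$ is the lowest containing node. Their left ends,
taken relative to $o(\nu)$, form an interval. Choose the first pair of distinct
nodes with the same label for which these intervals intersect, and let $g$ be
the distance between their origins.
\qed
\end{proof}

\section{Equivalence problem for straight-line programs}

This section contains the proof of our main result:

\begin{theorem}\label{thm:main}
The following problem belongs to $\NC^3$:

\medskip\noindent
INPUT: Two SLPs $\mathbb{A}_1$ and $\mathbb{A}_2$.

\noindent
QUESTION: $\val(\mathbb{A}_1)=\val(\mathbb{A}_2)$?
\end{theorem}
Sections~\ref{sec:lab} and~\ref{sec:assert} introduce labelings and assertions,
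together with the basic operations on them. Ingredients (i) and (ii) from the
introduction are provided in Sections~\ref{sec:count} and~\ref{sec:test},
respectively. In Section~\ref{sec:tables} we define tables and show how to
compose them, and in Section~\ref{sec:final} we assemble the algorithm.

Until Section~\ref{sec:final} we fix an SLP with $n$ variables and a power of
two $B$ with $2^{18}n^2\leq B\leq n^{O(1)}$. Let $\ell_i=B^i$ and $M=B^7$. All
indices $i$ will be polynomial in $n$, and positions are written in binary.
``Computable'' means computable in $\NC^2$. We work with two disjoint copies of
the SLP, called {\em side 1} and {\em side 2}.

\subsection{Labelings and equations}\label{sec:lab}

\begin{definition}[labeling]
Let $r\geq0$. An {\em $r$-labeling} $w$ assigns to every variable $X$ (of
either side) a mapping $w_X$ from $\dom(X)^{-r}$ to some set of labels, such
that $w_X(s+o(\nu))=w_Z(s)$ for every node $\nu$ with label $Z$ in the
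derivation tree of $X$ and every $s\in\dom(Z)^{-r}$.
\end{definition}
By restriction, an $r$-labeling is also an $r'$-labeling for all $r'\geq r$.
For $r\geq1$, the condition says that $w_X(s)$ only depends on the hook of
$[s-r,s+r]$. Thus, an $r$-labeling is given by an arbitrary choice of the
values $w_Z(s)$ for $s$ in the interval
$$
H_r(Z)=\{s\mid\{-1,0\}\subseteq[s-r,s+r]\subseteq\dom(Z)\}\subseteq[-r,r].
$$

\begin{example}
The words $\val(X)$ themselves form a $0$-labeling. Labeling each position by
the factor of radius $r$ around it gives an $r$-labeling. In general, a labeling
may depend on the grammar and may be different on the two sides.
\end{example}
An {\em equation} is a tuple $e=(X,I,Y,I+d)$ with variables $X,Y$ and intervals
$I\subseteq\dom(X)$, $I+d\subseteq\dom(Y)$. Its {\em offset} is $\off(e)=d$.
Either $X$ and $Y$ are on the same side, or $X$ is on side 1 and $Y$ is on
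side 2. In the latter case $e$ is a {\em cross equation}. Let $J=I+d$ and let
$w$ be a labeling that is defined on $I$ and $J$ (this will always be the
case).
\begin{itemize}
\item $e$ {\em holds} for $w$ if $w_X\rest I=w_Y\rest J$.
\item $e$ {\em holds up to $\ell$} for $w$ if $w_X\rest I^{-\ell}$ and
$w_Y\rest J^{-\ell}$ are equal or both $\ell$-periodic.
\item $e$ is {\em $\ell$-rigid} for $w$ if it is a cross equation that holds
for $w$ and $w_X\rest I^{-\ell}$ is not $\ell$-periodic.
\end{itemize}
An equation that holds also holds up to $\ell$, and the latter condition
becomes weaker as $\ell$ grows. A set of equations holds (up to $\ell$) if all
its members do.

\paragraph{\bf Shifts.}
For $\epsilon\in\Z$, the equation $e+\epsilon$ results from $e$ by adding
$\epsilon$ to those of its intervals that belong to a variable of side 2. For
an $r$-labeling $w$, we define the $(r+|\epsilon|)$-labeling $w^\epsilon$ by
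$w^\epsilon_X(s)=w_X(s)$ on side 1 and $w^\epsilon_Y(s)=w_Y(s+\epsilon)$ on
side 2. Directly from the definitions we get:
\begin{equation}\label{eq:shift}
\parbox{0.82\textwidth}{$e$ holds (holds up to $\ell$, is $\ell$-rigid) for
$w^\epsilon$ if and only if $e+\epsilon$ holds (holds up to $\ell$, is
$\ell$-rigid) for $w$.}
\end{equation}

\paragraph{\bf Period equations.}
Let $\pi\geq1$, and let $K=[s,t]\subseteq\dom(X)^{-\pi}\cap[-B^4\pi,B^4\pi]$ with
$|K|\geq3(n+1)\pi$. Let $g\leq3n\pi$ be the number computed in
Lemma~\ref{lem:rep} for $a=3\pi$. We define
$$
\per(X,K,\pi)=(X,[s,t-g],X,[s+g,t]).
$$
This equation says that $g$ is a period on $K$. The point is that a single
computable number $g$ works for all labelings.

\begin{lemma}\label{lem:per}
Let $w$ be a $\pi$-labeling.
\begin{enumerate}[(a)]
\item If $w_X\rest K$ is $\pi$-periodic, then $\per(X,K,\pi)$ holds.
\item If $\per(X,K,\pi)$ holds up to $\ell\geq3n\pi$, then
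$w_X\rest K^{-2\ell}$ is $\ell$-periodic.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), let $p\leq\pi$ be a period, and let $A$ and $A+g$ be as in
Lemma~\ref{lem:rep}. Since they have the same hook, $w_X(y)=w_X(y+g)$ for the
$\pi$ consecutive numbers $y\in A^{-\pi}$. Given $x,x+g\in K$, choose
$y\in A^{-\pi}$ with $y\equiv x \bmod p$. Then
$w_X(x)=w_X(y)=w_X(y+g)=w_X(x+g)$.
For (b), note that $g\leq\ell$ and $K^{-2\ell}\subseteq[s,t-g]^{-\ell}$. So
$w_X\rest K^{-2\ell}$ has period $g$ or is $\ell$-periodic, according to the two
alternatives in the definition.
\qed
\end{proof}

\subsection{Assertions and reductions}\label{sec:assert}

\begin{definition}[assertion]
An {\em assertion of level $i$} is an equation $(X,I,Y,J)$ with $|I|=10\ell_i$
and
$$
I^{+\ell_i}\subseteq\dom(X)\cap[-20\ell_i,20\ell_i],\qquad
J^{+\ell_i}\subseteq\dom(Y)\cap[-20\ell_i,20\ell_i].
$$
It is {\em roomy} if these inclusions are true for $I^{+2\ell_i}$ and
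$J^{+2\ell_i}$. It {\em holds weakly} if it holds up to $\ell_i$, and it is
{\em rigid} if it is $\ell_i$-rigid.
\end{definition}
The offset of an assertion of level $i$ lies in $[-40\ell_i,40\ell_i]$. If $F$
is roomy and $|\epsilon|\leq\ell_i$, then $F+\epsilon$ is again an assertion of
level $i$.

\begin{definition}[reduction]
Let $E$ be an equation or a set of equations, let $\Sigma$ be a set of
assertions of level $j$, and let $r\leq\ell_j$. Then $\Sigma$ is an
{\em $r$-reduction of $(E,\ell)$} if for every $r$-labeling:
\begin{enumerate}[(R1)]
\item If $E$ holds, then $\Sigma$ holds.
\item If $\Sigma$ holds weakly, then $E$ holds up to $\ell$.
\end{enumerate}
\end{definition}
A reduction remains one if $r$ is decreased or $\ell$ is increased. Reductions
can be composed: if $\Sigma$ has level $j$ and is an $r$-reduction of
$(E,\ell)$, then every $r$-reduction of $(\Sigma,\ell_j)$ is an $r$-reduction of
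$(E,\ell)$.

\begin{lemma}\label{lem:rigid}
If $\Sigma$ is an $r$-reduction of $(e,\ell)$ and $e$ is $\ell$-rigid for the
$r$-labeling $w$, then $\Sigma$ contains an assertion that is rigid for $w$.
\end{lemma}

\begin{proof}
By (R1), $\Sigma$ holds for $w$. Suppose that no member of $\Sigma$ is rigid.
Rename the labels on side 2 injectively, so that the two sides use disjoint
sets of labels. Afterwards $\Sigma$ still holds weakly: assertions within one
side are not affected, and cross assertions satisfy the periodic alternative.
By (R2), $e$ holds up to $\ell$. Its two words now use different labels, so they
are $\ell$-periodic. This contradicts the rigidity of $e$.
\qed
\end{proof}
An {\em $i$-equation} is an equation $(X,I,Y,J)$ with $|I|\geq10\ell_i$ such
that $I^{+3\ell_i}$ and $J^{+3\ell_i}$ are contained in $\dom(X)$ and $\dom(Y)$,
respectively, and in $[-\ell_{i+4},\ell_{i+4}]$.

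\begin{lemma}\label{lem:split}
For an $i$-equation $e=(X,I,Y,I+d)$ we can compute a set $\spl_i(e)$ of at most
$|I|/\ell_i$ assertions of level $i$ that is an $\ell_i$-reduction of
$(e,\ell_i)$. These assertions are roomy, and they stay roomy under shifts by
at most $\ell_i$.
\end{lemma}

\begin{proof}
Cover $I$ by subintervals $I_t$ of length $10\ell_i$, where consecutive left
ends have distance at most $\ell_i$. Using Lemma~\ref{lem:nav}, compute the hook
$(X_t,A_t)$ of $I_t^{+3\ell_i}$ in $X$ and the hook $(Y_t,A'_t)$ of
$(I_t+d)^{+3\ell_i}$ in $Y$. Output the equations
$(X_t,A_t^{-3\ell_i},Y_t,(A'_t)^{-3\ell_i})$. Since $A_t$ and $A'_t$ are
contained in $[-16\ell_i,16\ell_i]$, these are assertions with the required
room. For every $\ell_i$-labeling, the $t$-th assertion compares the same two
words as $(X,I_t,Y,I_t+d)$. This gives (R1). For (R2), apply
Lemma~\ref{lem:chain} to the intervals $I_t^{-\ell_i}$, whose union is
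$I^{-\ell_i}$.
\qed
\end{proof}
Next we round assertions. Let $i\geq2$ and $\lambda=\ell_{i-1}$. A {\em cell} of
$X$ of level $i$ is an interval $K$ of length $10\ell_i-3\lambda$ that starts at
a multiple of $\lambda$ and satisfies
$K^{+\ell_i}\subseteq\dom(X)\cap[-20\ell_i,20\ell_i]$. A variable has at most
$40B$ cells of each level. Let $F=(X,I,Y,J)$ be an assertion of level $i$ with
offset $d$. Let $I^\circ$ be the cell that starts at the least multiple of
$\lambda$ that is at least $\min I+\lambda$, and define $J^\circ$ in the same
way. Then $I^{-2\lambda}\subseteq I^\circ\subseteq I^{-\lambda}$. We set
\begin{align*}
F^\circ&=(X,I^\circ,Y,I^\circ+d),\\
\per(F)&=\{\per(X,(I^\circ)^{-2\lambda},\ell_{i-2}),\
           \per(Y,(J^\circ)^{-2\lambda},\ell_{i-2})\}.
\end{align*}
The set $\per(F)$ only depends on $X$, $Y$, and the two cells. We say that $F$
is {\em flat} for $w$ if it holds and $w_X\rest I^{-3\lambda}$ is
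$\ell_{i-2}$-periodic. A flat assertion is not rigid.

\begin{lemma}\label{lem:round}
The following is true for every $\ell_{i-2}$-labeling.
\begin{enumerate}[(a)]
\item If $F$ holds, then $F^\circ$ holds. If $F$ is flat, then $\per(F)$ holds.
\item If $F^\circ$ or $\per(F)$ holds up to $\ell_{i-1}$, then $F$ holds weakly.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $(I^\circ)^{-2\lambda}\subseteq I^{-3\lambda}$ and
$I^{-\ell_i}\subseteq I^{-6\lambda}\subseteq(I^\circ)^{-4\lambda}$, and likewise
for $J$. The statements on $F^\circ$ follow by restriction. Those on $\per(F)$
follow from Lemma~\ref{lem:per}, since $3n\ell_{i-2}\leq\lambda$.
\qed
\end{proof}

\begin{lemma}\label{lem:compact}
For a set $\Sigma$ of assertions of level $j\geq2$ we can compute a set
$\cmp(\Sigma)$ of at most $M$ assertions of level $j-1$ that is an
$\ell_{j-2}$-reduction of $(\Sigma,\ell_j)$. These assertions are roomy, and they
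stay roomy under shifts by at most $\ell_{j-1}$.
\end{lemma}

\begin{proof}
Call $F=(X,I,Y,I+d)\in\Sigma$ crowded if there is $G\in\Sigma$ with
$G^\circ=(X,I^\circ,Y,I^\circ+d')$ and $0<|d-d'|\leq\ell_{j-2}$. If $\Sigma$
holds for $w$, then $w_Y(s+d)=w_X(s)=w_Y(s+d')$ for all $s\in I^\circ$. Hence
$w_X\rest I^\circ$ has period $|d-d'|$, and $F$ is flat.

Replace every crowded $F$ by $\per(F)$ and every other $F$ by $F^\circ$, and
apply $\spl_{j-1}$ to the resulting $(j-1)$-equations. By
Lemmas~\ref{lem:split} and~\ref{lem:round} this yields a reduction. There are at
most $(2n)^2\cdot40B\cdot(80B^2+1)$ different equations $F^\circ$ with $F$ not
crowded, and at most $2n\cdot40B$ different period equations. Each of them is
split into at most $10B$ assertions. The total is less than $M$.
\qed
\end{proof}

\subsection{Counting non-periodic offsets}\label{sec:count}

For a fixed labeling, two matches at nearby offsets force a short period. The
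following lemma is the heart of the proof. It bounds the number of offsets even
if every offset comes with a labeling of its own.

\begin{lemma}\label{lem:count}
Let $X$ be a variable of side 1 and $Y$ a variable of side 2. Let
$1\leq r\leq\Delta$ and $L\geq10n^2\Delta$, let $K$ be an interval with
$|K|\geq4L$, and let $S\subseteq[d_0,d_0+\Delta]$. Assume that for every $d\in S$
there is an $r$-labeling $w^d$ with labels in $\{0,1\}$ such that $(X,K,Y,K+d)$
holds for $w^d$ and $w^d_X\rest K^{-L}$ is not $L$-periodic. Then $S$ is covered
by $4n^2$ intervals of length $8r+1$.
\end{lemma}

\begin{proof}
We compute with Laurent polynomials over $\Q$. For a variable $Z$ of side 1 let
$A_Z=\sum_\nu x^{o(\nu)}$, where $\nu$ ranges over the nodes with label $Z$ in
the tree of $X$. For $Z$ on side 2 let $A_Z=x^{-d_0}\sum_\nu x^{o(\nu)}$, where
$\nu$ ranges over the nodes with label $Z$ in the tree of $Y$. Let $A$ be the
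column vector of these $2n$ polynomials. For $d\in S$ let $f^d_1$ (resp.,
$f^d_2$) be the row vector with the entries $\sum_{s\in H_r(Z)}w^d_Z(s)x^s$ for
$Z$ on side 1 (resp., side 2). Since every interval $[s-r,s+r]$ has exactly one
lowest node above it, we have
$$
(f^d_1,0)\cdot A=\sum_s w^d_X(s)x^s,\qquad
(0,f^d_2)\cdot A=x^{-d_0}\sum_s w^d_Y(s)x^s .
$$
Let $\rho_d=(f^d_1,-x^{d_0-d}f^d_2)$. All exponents in $\rho_d$ lie in
$[-2\Delta,2\Delta]$. By assumption, the coefficient of $x^s$ in $\rho_d\cdot A$
vanishes for every $s\in K$. Let $V\subseteq\Q(x)^{2n}$ be the span of the rows
$\rho_d$ over the field $\Q(x)$.

\medskip\noindent
{\em Claim.} For no $d\in S$ does $(f^d_1,0)$ belong to $V$.

\medskip\noindent
{\em Proof of the claim.}
Assume that $(f^d_1,0)\in V$, and choose a basis of $V$ among the rows $\rho_c$.
Cramer's rule gives an identity $\mu\cdot(f^d_1,0)=\sum_c\mu_c\rho_c$, where
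$\mu\neq0$ and the $\mu_c$ are determinants of order at most $2n$ (and $\mu=1$ if
$V=0$). Their exponents lie in $[-E,E]$ for $E=4n\Delta$. Multiplying by $A$, we
see that the coefficient of $x^t$ in $\mu\cdot\sum_sw^d_X(s)x^s$ vanishes for
all $t\in K^{-E}$. Thus, on $K^{-2E}$ the sequence $w^d_X$ satisfies a linear
recurrence of order at most $2E$ with constant coefficients, of which the first
and the last are nonzero.

Apply Lemma~\ref{lem:rep} to $K^{-2E}$ with $a=2E+2r\leq10n\Delta$. This is
possible because $|K|-4E\geq2L\geq(n+1)a$. We obtain $1\leq g\leq na\leq L$ such
that $w^d_X(s)=w^d_X(s+g)$ for $2E$ consecutive numbers $s$ with
$s,s+g\in K^{-2E}$. The difference $w^d_X(s)-w^d_X(s+g)$ satisfies the same
recurrence, which can be run in both directions. So it vanishes whenever
$s,s+g\in K^{-2E}$. Since $2E\leq L$, the word $w^d_X\rest K^{-L}$ has period
$g$. This contradiction proves the claim.

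\medskip\noindent
By the claim, none of the linear forms $(\alpha,\beta)\mapsto f^d_1\alpha$
vanishes identically on the space of all column vectors $(\alpha,\beta)$ that
are annihilated by $V$. A vector space over an infinite field is not a finite
union of proper subspaces. Hence there are $\alpha,\beta\in\Q(x)^n$ such that
$f^d_1\alpha=x^{d_0-d}f^d_2\beta\neq0$ for all $d\in S$. Let the degree of a
nonzero rational function be the degree of its numerator minus the degree of its
denominator. Then
\begin{equation}\label{eq:deg}
d-d_0=\deg(f^d_2\beta)-\deg(f^d_1\alpha)\qquad\text{for all } d\in S.
\end{equation}
Consider the functions $f\alpha$, where $f$ is a row of Laurent polynomials with
exponents in $[-2r,2r]$. They form a $\Q$-vector space of dimension at most
$n(4r+1)$. Functions of different degrees are linearly independent, so at most
$n(4r+1)$ degrees occur in this space. Among them are all numbers
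$\deg(f^d_1\alpha)+t$ with $|t|\leq r$. Therefore, a maximal subset of
$\{\deg(f^d_1\alpha)\mid d\in S\}$ with pairwise distances greater than $2r$ has
at most $n(4r+1)/(2r+1)<2n$ elements, and every $\deg(f^d_1\alpha)$ is within
distance $2r$ of one of them. The same applies to the numbers
$\deg(f^d_2\beta)$. By \eqref{eq:deg}, every $d\in S$ is within distance $4r$ of
one of at most $4n^2$ numbers.
\qed
\end{proof}

\subsection{An approximate implication test}\label{sec:test}

In order to use Lemma~\ref{lem:count} in an algorithm, we have to find out
whether one set of assertions forces another one. An approximate answer is
sufficient.

\begin{lemma}\label{lem:test}
Let $j\geq4$, $r=\ell_{j-2}$, and $h=\ell_{j-3}$. Given sets $\Sigma,\Sigma'$ of
assertions of level $j$, we can compute one of the following two statements
that is true:
\begin{enumerate}[(A)]
\item There is an $r$-labeling with labels in $\{0,1\}$ for which $\Sigma$ holds
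weakly and $\Sigma'$ does not hold.
\item For every $2h$-labeling for which $\Sigma$ holds, $\Sigma'$ holds weakly.
\end{enumerate}
\end{lemma}

\begin{proof}
A {\em point} is a pair $(X,s)$ of a variable and an integer. A {\em link} is a
tuple $(X,A,Y,d)$, where $A$ is a nonempty interval. We take the following
links:
\begin{enumerate}[(1)]
\item $(X,I^{-\ell_j},Y,d)$ for every $(X,I,Y,I+d)\in\Sigma$;
\item $(X,A,Z,-o(\nu))$ for every $X$ and every node $\nu$ with label $Z$ in the
tree of $X$ such that $A=(H_r(Z)+o(\nu))\cap[-20\ell_j,20\ell_j]$ is nonempty;
\item the reverse $(Y,A+d,X,-d)$ of every link $(X,A,Y,d)$ from (1) and (2).
\end{enumerate}
By Lemma~\ref{lem:nav}, this is a computable list. All its intervals lie in
$[-20\ell_j,20\ell_j]$. A {\em $\tau$-step} leads from $(X,s)$ to $(Y,s+d)$ if
there is a link $(X,A,Y,d)$ with $s\in A^{+\tau}$. A {\em $\tau$-walk} is a
possibly empty sequence of $\tau$-steps. Adding a number $\epsilon$ with
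$|\epsilon|\leq h$ to all points of a $\tau$-walk gives a $(\tau+h)$-walk. The
$0$-steps form an undirected graph on the points.

\paragraph{\bf Exploring the graph.}
Let $R=86nB^3$ and $\kappa=\lceil\log_2R\rceil$. Note that
$(2\kappa+2)h\leq r/4$. For $0\leq t\leq\kappa$ and every point $x$ we define a
set $N_t(x)$ of at most $R+1$ points such that:
\begin{enumerate}[(i)]
\item Every point of $N_t(x)$ is the end of a $(\kappa+t+2)h$-walk from $x$.
\item If $|N_t(x)|\leq R$, then $N_t(x)$ contains the end of every
$(\kappa-t)h$-walk from $x$ with at most $2^t$ steps.
\end{enumerate}
First let $x=(X,s)$ be a grid point, which means that $h$ divides $s$. Then
$N_0(x)$ consists of $x$ and the targets of all $(\kappa+1)h$-steps from $x$, and
$$
N_{t+1}(x)=N_t(x)\cup\bigcup_{y\in N_t(x)}N_t(y).
$$
In both cases we only keep the first $R+1$ points if there are more. For
$0<\epsilon<h$, the set $N_t(X,s+\epsilon)$ results from $N_t(X,s)$ by adding
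$\epsilon$ to all points. We verify (i) and (ii) by induction on $t$. At a grid
point, the definition of $N_0$, respectively the induction hypothesis for $t-1$,
yields (i) even for $(\kappa+t+1)h$-walks and (ii) even for
$(\kappa-t+1)h$-walks. The spare $h$ accounts for the shift by $\epsilon$.

Grid points with $|s|>21\ell_j$ satisfy $N_t(x)=\{x\}$, and there are only
polynomially many other grid points. Each of the $\kappa=O(\log n)$ rounds is in
$\NC^1$. Thus $N(x):=N_\kappa(x)$ is computable.

\paragraph{\bf The test.}
For every $(X,I,Y,I+d)\in\Sigma'$ and every multiple of $h$ added to
$\min I^{-\ell_j}$ that gives a number $s\in I^{-\ell_j}$, we call the points
$(X,s)$ and $(Y,s+d)$ a {\em sample pair}. There are polynomially many sample
pairs. We answer (A) if some sample pair can be ordered as $x,y$ such that
$|N(x)|\leq R$ and $y\notin N(x)$. Otherwise we answer (B).

\medskip\noindent
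{\em Case 1.} The answer is (A). Let $\Gamma$ be the connected component of $x$
with respect to $0$-steps. If $\Gamma$ had more than $R$ points, then $R+1$ of
them would be reachable from $x$ in at most $R$ steps, contradicting (ii). So
all of $\Gamma$ is reachable in at most $R$ steps. Hence $\Gamma\subseteq N(x)$
and $y\notin\Gamma$. Define an $r$-labeling $w$ by setting, for $s\in H_r(Z)$,
$w_Z(s)=1$ if $(Z,s)\in\Gamma$ and $w_Z(s)=0$ otherwise. Because of the links
(2), for all $s\in\dom(X)^{-r}\cap[-20\ell_j,20\ell_j]$ we have $w_X(s)=1$ if and
only if $(X,s)\in\Gamma$. Because of the links (1), $\Sigma$ holds weakly. Since
$x$ and $y$ receive different labels, $\Sigma'$ does not hold.

\medskip\noindent
{\em Case 2.} The answer is (B). Let $w$ be a $2h$-labeling for which $\Sigma$
holds. The {\em view} of $(X,s)$ is the word $w_X\rest[s-r/4,s+r/4]$. The two
ends of an $(r/4)$-step have views, and these are equal. For a link (1) this is
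true because $A^{+r/2}\subseteq I$. For a link (2) it is true because
$H_r(Z)^{+r/2}\subseteq\dom(Z)^{-2h}$. Reverse links are symmetric.

Let $x$ belong to a sample pair. By (i), all points of $N(x)$ have the same view
as $x$, and their positions lie in $[-21\ell_j,21\ell_j]$. This interval is
covered by $43B^3$ intervals of length $h$, and there are $2n$ variables. Hence,
if $|N(x)|>R$, then $N(x)$ contains two points with the same variable at a
distance less than $h$. In that case the view of $x$ is $h$-periodic.

Now, for every sample pair $x,y$ we have $y\in N(x)$, or $x\in N(y)$, or both
sets have more than $R$ points. So the two views are equal or both $h$-periodic.
For a fixed assertion $(X,I,Y,J)\in\Sigma'$, the views of its samples cover
$I^{-\ell_j}$, and consecutive ones overlap in at least $2h$ positions. By
Lemma~\ref{lem:chain} the assertion holds weakly.
\qed
\end{proof}

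\subsection{Tables}\label{sec:tables}

\begin{definition}[table]
Let $i>j\geq3$. An {\em $(i,j)$-table} is a data structure that provides the
following:
\begin{enumerate}[(T1)]
\item For every given cross assertion $F$ of level $i$, a computable set $T(F)$
of at most $M$ roomy assertions of level $j$ that is an $\ell_{j-2}$-reduction of
$(F,\ell_i)$.
\item For all $X$ on side 1 and $Y$ on side 2, a list $D(X,Y)$ of at most $M$
integers with the following property. If an assertion $F=(X,I,Y,J)$ of level $i$
is rigid for some $\ell_{j-2}$-labeling, then $\off(F)$ is within distance
$\ell_{j-2}$ of a member of $D(X,Y)$.
\end{enumerate}
\end{definition}
We also write $D(F)$ for $D(X,Y)$. Property (T1) extends to an assertion $F$
whose variables are both on the same side. Turn $F$ into a cross assertion $F'$
by taking the appropriate copies of its variables, and move all variables in
$T(F')$ back to the side of $F$. This is a reduction, as one sees by applying
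(T1) to the labeling that repeats the side of $F$ on both sides. For a set
$\Sigma$ let $T(\Sigma)=\bigcup_{F\in\Sigma}T(F)$.

An $(i,i-1)$-table is obtained by setting $T(F)=\spl_{i-1}(F)$ and letting
$D(X,Y)$ consist of all multiples of $\ell_{i-3}$ in $[-40\ell_i,40\ell_i]$.
Tables that span more levels come from the next proposition.

\begin{proposition}\label{prop:compose}
Let $i>k>j\geq4$. From an $(i,k)$-table $(T_1,D_1)$ and a $(k,j)$-table
$(T_2,D_2)$ we can compute an $(i+3,j-1)$-table. Its size is bounded by a fixed
polynomial in $B$ and $i$, and it can be queried without access to the two
given tables.
\end{proposition}

\begin{proof}
Let $i'=i+3$, $\lambda=\ell_{i'-1}$, $r=\ell_{j-2}$, and $h=\ell_{j-3}$. The new
table has to be correct for $h$-labelings, and its lists need precision $h$. For
an $i$-equation $e$, the set
$$
U(e)=T_2(T_1(\spl_i(e)))
$$
is computable, has level $j$, and is an $r$-reduction of $(e,\ell_i)$.

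We treat in parallel all triples $(X,K,Y)$, where $X$ is on side 1, $Y$ is on
side 2, and $K$ is a cell of $X$ of level $i'$. Fix such a triple and let
$e(c)=(X,K,Y,K+c)$. Call $c$ {\em admissible} if
$(K+c)^{+3\ell_i}\subseteq\dom(Y)\cap[-20\ell_{i'},20\ell_{i'}]$. Then $e(c)$ is an
$i$-equation and $|c|\leq40\ell_{i'}$.

In the following, $F=(X,I,Y,I+d)$ denotes an arbitrary assertion of level $i'$
with $I^\circ=K$. Thus $F^\circ=e(d)$, and all integers within distance
$\lambda$ of $d$ are admissible. We write $d=\tilde d+\epsilon$, where $\tilde d$
is a multiple of $h$ and $0\leq\epsilon<h$.

\paragraph{\bf Step 1: candidates.}
We approximate the possible rigid offsets in three stages.
\begin{itemize}
\item $C_1$ is the set of all admissible multiples of $\ell_{i-1}$.
\item $C_2$ is the set of all admissible multiples of $\ell_{k-3}$ within
distance $2\ell_{k-2}$ of a number $c+z-\off(G)$, where $c\in C_1$,
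$G\in\spl_i(e(c))$ is a cross assertion, and $z\in D_1(G)$.
\item $C_3$ is the set of all admissible multiples of $h$ within distance $2r$
of a number $c+z-\off(G)$, where $c\in C_2$, $G\in T_1(\spl_i(e(c)))$ is a cross
assertion, and $z\in D_2(G)$.
\end{itemize}
These sets have size $B^{O(1)}$ and are computable.

\medskip\noindent
{\em Claim 1:} If $e(d)$ is $\ell_i$-rigid for an $h$-labeling $w$, then
$\tilde d\in C_3$.

\medskip\noindent
{\em Proof of Claim 1:}
Let $c\in C_1$ be $d$ rounded down to a multiple of $\ell_{i-1}$. By
\eqref{eq:shift}, $e(c)$ is $\ell_i$-rigid for $w^{d-c}$, which is an
$\ell_i$-labeling. By Lemma~\ref{lem:rigid}, some $G\in\spl_i(e(c))$ is rigid for
$w^{d-c}$. Since $G$ is roomy, $G+(d-c)$ is an assertion of level $i$, and it is
rigid for $w$. By (T2), its offset $\off(G)+d-c$ is within distance $\ell_{k-2}$
of some $z\in D_1(G)$. Hence the number $c'$ obtained by rounding $d$ down to a
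multiple of $\ell_{k-3}$ belongs to $C_2$.

Now repeat the argument with $c'$. The labeling $w^{d-c'}$ is an
$\ell_{k-2}$-labeling, and $T_1(\spl_i(e(c')))$ is an $\ell_{k-2}$-reduction of
$(e(c'),\ell_i)$ that consists of roomy assertions of level $k$. So it contains
an assertion $G$ such that $G+(d-c')$ has level $k$ and is rigid for $w$. By
(T2), $\off(G)+d-c'$ is within distance $r$ of some $z\in D_2(G)$. Hence
$\tilde d\in C_3$.

\paragraph{\bf Step 2: pruning.}
The size of $C_3$ is a power of $M$, so we cannot afford to store all
candidates. Let $P$ be the $i$-equation $\per(X,K^{-2\ell_i},\ell_i)$. For every
$c\in C_3$ we apply Lemma~\ref{lem:test} to $\Sigma=U(e(c))$ and $\Sigma'=U(P)$.
We {\em keep} $c$ if the answer is (A).

\medskip\noindent
{\em Claim 2:} If $F$ holds for an $h$-labeling $w$ and $\tilde d$ is not kept,
then $F$ is flat for $w$.

\medskip\noindent
{\em Proof of Claim 2:}
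Since $I^{-3\lambda}\subseteq K^{-\lambda}$ and $\ell_{i'-2}=\ell_{i+1}$, it
suffices to show that $w_X\rest K^{-\lambda}$ is $\ell_{i+1}$-periodic. The
equation $e(d)$ holds for $w$. If $\tilde d\notin C_3$, then
$w_X\rest K^{-\ell_i}$ is $\ell_i$-periodic by Claim~1, and we are done.
Otherwise the answer for $\tilde d$ was (B). By \eqref{eq:shift}, $e(\tilde d)$
holds for the $2h$-labeling $w^\epsilon$, and by (R1) so does $U(e(\tilde d))$. By
(B), $U(P)$ holds weakly for $w^\epsilon$. By (R2), $P$ holds up to $\ell_i$, and
hence up to $\ell_{i+1}\geq3n\ell_i$. Since $w^\epsilon$ and $w$ agree on side 1,
Lemma~\ref{lem:per}(b) shows that $w_X$ is $\ell_{i+1}$-periodic on
$K^{-(2\ell_i+2\ell_{i+1})}\supseteq K^{-\lambda}$.

\medskip\noindent
{\em Claim 3:} At most $3000\,n^2B^5$ numbers are kept.

\medskip\noindent
{\em Proof of Claim 3:}
If $c$ is kept, then there is an $r$-labeling $w$ with labels in $\{0,1\}$ for
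which $U(e(c))$ holds weakly and $U(P)$ does not hold. By (R1), $P$ does not
hold. So by Lemma~\ref{lem:per}(a), $w_X\rest K^{-2\ell_i}$ is not
$\ell_i$-periodic. By (R2), $e(c)$ holds up to $\ell_i$. The periodic alternative
is excluded, so $(X,K^{-\ell_i},Y,K^{-\ell_i}+c)$ holds for $w$.

Cut $[-40\ell_{i'},40\ell_{i'}]$ into at most $81B^4$ intervals of length
$\ell_{i-1}$. To the kept numbers in one of these intervals we apply
Lemma~\ref{lem:count}, with $\Delta=\ell_{i-1}$, $L=\ell_i$, and $K^{-\ell_i}$ in
place of $K$. Since kept numbers are multiples of $h=r/B$, the interval contains
at most $4n^2(8B+1)\leq36n^2B$ of them. This proves the claim.

\paragraph{\bf Step 3: the new table.}
Let $D(X,Y)$ consist of all numbers that are kept for some cell $K$ of $X$. By
Claim~3 there are at most $40B\cdot3000\,n^2B^5\leq M$ of them. For every triple
$(X,K,Y)$ and every kept $c$ we store the set $\Sigma_c=\cmp(U(e(c)))$. Moreover,
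for every pair of cells of $X$ and $Y$ we store the set $\cmp(U(\per(F)))$, which
only depends on these cells. Here $U$ is applied to both $i$-equations in
$\per(F)$. By Lemma~\ref{lem:compact}, the stored sets are $r$-reductions of
$(e(c),\ell_i)$ and $(\per(F),\ell_i)$, respectively. We define
$$
T(F)=\begin{cases}
\{G+\epsilon\mid G\in\Sigma_{\tilde d}\}&\text{if $\tilde d$ is kept,}\\
\cmp(U(\per(F)))&\text{otherwise.}
\end{cases}
$$
This is a set of at most $M$ roomy assertions of level $j-1$, and it is obtained
from the stored data by a lookup and a shift.

To verify (T1), let $w$ be an $h$-labeling. If $\tilde d$ is not kept, then (R1)
follows from Claim~2 and Lemma~\ref{lem:round}(a), and (R2) follows from
Lemma~\ref{lem:round}(b). Now assume that $\tilde d$ is kept. Note that
$w^\epsilon$ is an $r$-labeling. If $F$ holds for $w$, then $e(\tilde d)$ and
hence $\Sigma_{\tilde d}$ hold for $w^\epsilon$, so $T(F)$ holds for $w$. If $T(F)$
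holds weakly for $w$, then $\Sigma_{\tilde d}$ holds weakly for $w^\epsilon$. Thus
$e(\tilde d)$ holds up to $\ell_i$ for $w^\epsilon$, which means that $F^\circ$
holds up to $\ell_i$ for $w$. By Lemma~\ref{lem:round}(b), $F$ holds weakly.

Finally, if $F$ is rigid for an $h$-labeling, then it is not flat. By Claim~2,
$\tilde d\in D(X,Y)$, and $|d-\tilde d|<h$. This is (T2).

The construction consists of a constant number of $\NC^2$-stages, each of which
is applied to $B^{O(1)}$ objects in parallel.
\qed
\end{proof}

\subsection{A parallel equivalence test}\label{sec:final}

It takes no extra effort to prove Theorem~\ref{thm:main} for ultimately periodic
$\omega$-words.

\begin{theorem}\label{thm:omega}
The following problem belongs to $\NC^3$:

\medskip\noindent
INPUT: SLPs for nonempty words $u_1,v_1,u_2,v_2$.

\noindent
QUESTION: $u_1v_1^\omega=u_2v_2^\omega$?
\end{theorem}

\begin{proof}
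Let $m$ be the total number of variables. We may assume that $m$ exceeds a
suitable constant. Let $B$ be the least power of two with $B\geq m^3$. Define
$k_t=5\cdot2^t-4$, so that $k_0=1$ and $k_{t+1}=2k_t+4$. Let
$q=\lceil\log_2m\rceil$ and $i=k_q+3$. Then $m\leq i\leq10m$, and $\ell_i$ is
larger than $|u_1v_1u_2v_2|$. By the theorem of Fine and Wilf, the two
$\omega$-words are equal if they agree on their first $\ell_i$ letters.

Let $\#$ be a new letter. By iterated squaring, we extend the union of the given
SLPs by variables $S_1$ and $S_2$. The left child of $S_a$ generates
$\#^{32\ell_i}$ and its right child generates $u_av_a^{32\ell_i}$. The resulting
SLP has $n=O(m\log m)$ variables, so $B\geq2^{18}n^2$. Let
$$
F=(S_1,I,S_2,I)\quad\text{with}\quad I=[-5\ell_i,5\ell_i-1],
$$
where $S_1$ is taken from side 1 and $S_2$ from side 2. This is an assertion of
level $i$. Let $w$ be the $0$-labeling that consists of the words $\val(X)$. If
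the two $\omega$-words are equal, then $F$ holds for $w$. Conversely, assume that
$F$ holds weakly. The word $w_{S_1}\rest I^{-\ell_i}$ is not $\ell_i$-periodic,
because all its negative positions carry $\#$ and position $0$ does not. Hence
the two words agree on $I^{-\ell_i}$, and the $\omega$-words are equal.

For $t=0,\ldots,q$ we compute a $(j+k_t,j)$-table for every $j$ with
$3\leq j\leq i-k_t$. For $t=0$ these tables were described before
Proposition~\ref{prop:compose}. A $(j+k_{t+1},j)$-table is obtained by applying
that proposition to a $(j+1+2k_t,\,j+1+k_t)$-table and a $(j+1+k_t,\,j+1)$-table.
In the end we have an $(i,3)$-table, and we compute $T(F)$.

The intervals of the assertions in $T(F)$ lie in $[-20B^3,20B^3]$. So we can
write down their letters, using Lemma~\ref{lem:nav} with $\ell=1$. We accept if
and only if all these assertions hold for $w$. If the $\omega$-words are equal,
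then we accept by (R1). If we accept, then $F$ holds weakly by (R2), and the
$\omega$-words are equal.

\paragraph{\bf Runtime.}
There are $q+1=O(\log m)$ rounds, and each round computes $O(m)$ tables in
parallel. All numbers have $O(m\log m)$ bits. The bound $M$ in (T1) and (T2) is
the same in every round. Hence all rounds are carried out by logspace-uniform
circuits of depth $O(\log^2m)$, whose size is bounded by one fixed polynomial.
The total depth is $O(\log^3m)$.
\qed
\end{proof}

\noindent
{\em Proof of Theorem~\ref{thm:main}.}
Apply Theorem~\ref{thm:omega} with $u_a=\val(\mathbb{A}_a)$ and $v_1=v_2=\$$,
where $\$$ is a new letter.
\qed

\begin{corollary}
The equivalence problem for SLPs can be solved in deterministic space
$O(\log^3n)$. It is not $\Ptime$-complete under logspace reductions unless
$\Ptime=\NC$.
\end{corollary}
A {\em partitioned DFA} \cite{LM11} is a DFA over an ordered alphabet whose final
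states are colored. It defines a {\em regular word}: its language is ordered
lexicographically, and every accepted word is colored by the state that it
reaches.

\begin{corollary}\label{cor:dfa}
The following problem belongs to $\NC^3$:

\medskip\noindent
INPUT: Two acyclic partitioned DFAs.

\noindent
QUESTION: Do they define isomorphic regular words?
\end{corollary}

\begin{proof}
Delete all states from which no final state is reachable; the case of an empty
language is trivial. Make every remaining state a variable. Its right-hand side
consists of its color, if it is final, followed by its successor states in the
order of the transition labels. This yields SLPs for the two finite regular
words, and we apply Theorem~\ref{thm:main}.
\qed
\end{proof}

\section{Conclusion and open problems}

Table~\ref{tab:iso} places our result among the isomorphism problems for
structures given by DFAs that were studied in \cite{LM11}. All entries except
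the one for acyclic DFAs and words are from that paper. Unless $\Ptime=\NC$,
succinctly given finite words are easier to compare than succinctly given finite
unordered trees.

\begin{table}[t]
\centering
\begin{tabular}{c|c|c|c}
 & \ unordered trees\ \ & \ linear orders\ \ & words \\ \hline
acyclic DFA & $\Ptime$-complete & $\mathsf{C}_=\mathsf{L}$-complete &
 \ in $\NC^3$ (Corollary~\ref{cor:dfa}) \\ \hline
arbitrary DFA\ \ & $\Ptime$-complete & $\Ptime$-complete & $\Ptime$-complete \\ \hline
\end{tabular}\medskip
\caption{\label{tab:iso}Isomorphism problems for structures given by DFAs}
\end{table}

Several questions remain. We made no attempt to optimize the size of our
circuits, which is a polynomial of large degree. We also do not know whether the
depth can be lowered to $O(\log^2n)$, the depth of the randomized algorithm from
\cite{KL18}. A natural next problem is whether one SLP-compressed word occurs in
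another one. Property (T2) provides candidates for the position of a
non-periodic occurrence, but the two ends of the pattern need an additional
argument. Finally, our method relies on the theorem of Fine and Wilf and does
not cover two-dimensional SLPs, for which membership of the equivalence problem
in $\Ptime$ is posed as an open problem in \cite{KL18}.

\end{document}
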